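\documentclass[11pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Kp}{\mathbb{K}^{\mathrm{pf}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\scal}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\codim}{codim}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
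\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{assumption}{Working assumption}
\newtheorem*{Mtheorem}{Main Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Very free curves on Fano complete intersections]{Stability of the tangent bundle and very free curves on Fano complete intersections in positive characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a smooth Fano complete intersection in a projective space over an algebraically closed field $k$ of characteristic $p>0$. No condition is imposed on $p$, on the degrees of the equations or on the index. We prove that $X$ contains a very free rational curve, so that it is separably rationally connected. The curve is obtained from the Frobenius semistability of the tangent bundle of $X$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be a smooth Fano complete intersection of degrees $d_1,\ldots,d_c$ over an algebraically closed field $k$. A nonconstant map $f:\PP^1\to X$ is \emph{free} if $f^*TX$ is globally generated, and \emph{very free} if $f^*TX$ is ample. The existence of a very free curve is equivalent to separable rational connectedness \cite[IV.3.7]{Ko1}. In characteristic zero every Fano manifold has this property \cite{Ca,KMM}. In positive characteristic the same arguments give only chains of rational curves, and Koll\'ar asked whether very free curves still exist. Waldron and Witaszek have recently found a smooth Fano fourfold with no free curve \cite{WW}. For complete intersections, and already for hypersurfaces, the question has remained open; see \cite{Ti}, \cite[Question 1.1]{BMR} and \cite{LT}.

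The answer is known to be positive when $X$ is general, by Zhu \cite{Zh} and Chen--Zhu \cite{CZ}. Starr, Tian and Zong \cite{STZ} treated all smooth $X$ of index at least two when $p>\max d_i$, and hypersurfaces of index one under a stronger condition on $p$. In arbitrary characteristic the answer is known for some hypersurfaces of small degree, such as quartics in $\PP^N$ with $N\geq12$ \cite{BMR}. Free curves of low degree cannot settle the problem, since Cheng \cite{Ch} showed that the least degree of a free curve can grow faster than linearly in $N$.

Our starting point is the stability of $TX$, which throughout means slope stability. Biswas, Chaput and Mourougane \cite{BCM} proved that the tangent bundle of $G/P$ and all its Frobenius pull-backs are stable, apart from a few small characteristics. On $G/P$ very free curves are at hand, and one may ask whether such a property forces them to exist on other varieties. Tian \cite{Ti} showed that stability turns a free curve into a very free one. Jovinelly, Lehmann and Riedl obtain very free curves of higher genus from the positivity of the tangent bundle; see \cite{JLR}. Neither method produces a first free rational curve.

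The main Theorem of this paper says that every smooth Fano complete intersection is separably rationally connected, in every characteristic. It implies weak approximation at the places of good reduction over function fields of curves, and the finiteness of $R$-equivalence over local fields.

The proof runs as follows. We construct the curve over a field of Laurent series in $t$ by patching two discs. The first disc is built from \emph{bubbles}. These are families of formal discs that degenerate to the generic arc of $X$, and the rational curves that split off need not be free. Frobenius semistability shows that $TX$ is positive along a bubble. We then place many bubbles on one disc. Its boundary values can be moved in all directions and to high order, at the cost of a power of $t$ that does not depend on the number of bubbles. The second disc comes from rational chain connectedness. After a Frobenius twist, its boundary approximates that of the first disc to any required precision, and its complexity depends only on this precision. Newton's method then joins the two discs into a very free curve.

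Several of the tools are adapted from elsewhere. The description of deformations of arcs by finitely many equations is that of Grinberg--Kazhdan and Drinfeld \cite{Dr}. The gluing of bubbles is a dimension count like the smoothing of combs in \cite{KMM}. Lemma \ref{lemm:balance} is a variant of Langton's theorem \cite{Lt}, proved by convexity on a building. Lemma \ref{lemm:hecke} uses a filtration of the kind introduced by Faltings and W\"ustholz \cite{FW}; as in \cite{BCM}, its uniqueness forces it to be invariant. The last step is formal patching, as in \cite{HH}.

\section{Tangent bundle of $X$}\label{sec:tangent}

Let $k$ be algebraically closed of characteristic $p>0$. Let $X\subset\PP^N$ be a smooth complete intersection defined by forms $F=(F_1,\ldots,F_c)$ of degrees $d_i\geq2$, with $c\geq1$. Put
$$n=N-c\,,\qquad \iota=N+1-\sum d_i\,.$$
In Sections \ref{sec:tangent}--\ref{sec:bubble} we assume that $n\geq3$ and $\iota\geq1$. Then $\Pic X$ is generated by $\cO(1)$, we have $\det TX=\cO(\iota)$, and $\iota\leq n$. The letter $q$ always denotes a power of $p$, and $\Fr_q$ is the corresponding power of the absolute Frobenius morphism. A bundle is \emph{Frobenius semistable} if all its pull-backs by the $\Fr_q$ are semistable. The bundle of $l$-jets of arcs in $X$ will be denoted by $\pi:J_lX\to X$.

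\begin{proposition}\label{prop:semistable}
The bundle $TX$ is Frobenius semistable. If $1\leq r\leq n$ and $\pi^*\big((\bigwedge^r\Fr_q^*\Omega_X)(m)\big)$ has a nonzero section on $J_lX$, then $m\geq qr/n$.
\end{proposition}

\begin{proof}
For $0<r<n$ and $m<r$ we have $H^0(X,\Omega^r_X(m))=0$; see \cite{Ti}. Since $\iota\leq n$, it follows that $\Omega_X$ is semistable. Its slope is negative, so every semistable bundle on $X$ is Frobenius semistable \cite[Theorem 2.1]{MR2}. Tensor, exterior and symmetric powers of Frobenius semistable bundles, and their tensor products, are semistable \cite{RR}.

Each map $J_iX\to J_{i-1}X$ is a torsor under the pull-back of $TX$. Hence $\pi_*\cO$ is filtered by tensor products of symmetric powers of $\Omega_X$. A section as in the statement therefore gives a nonzero section of a semistable bundle of slope at most $(m-qr\iota/n)\deg X$.
\end{proof}

The next statement is needed only when $\iota=1$. Results of this kind are due to Jovinelly, Lehmann and Riedl (see \cite{JLR}); we include a proof.

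\begin{proposition}\label{prop:curve}
There are a smooth projective curve $C$ and a map $f:C\to X$ such that $f^*TX$ is ample.
\end{proposition}

\begin{proof}
Let $\Pi=|\cO_{\PP^N}(a)|^{n-1}$, let $Z\subset X\times\Pi$ be the incidence variety, and let $C$ be the generic fiber of $Z\to\Pi$. Ampleness is an open condition, so it suffices to show that $TX|_C$ is ample for some $a$. Suppose that it is not.

For some $q$, the Harder--Narasimhan quotients of $\Fr_q^*TX|_C$ are Frobenius semistable \cite[Theorem 2.7]{La}. The least of their slopes is $\leq0$, and the mean slope is $q\iota\deg C/n$. So some term $P$ of the filtration, with quotient $Q$, satisfies
\begin{equation}\label{eq:gap}
\mu_{\max}(P^\vee\otimes Q)\leq-q\deg C/n^2\,.
\end{equation}
If $q>1$ and $P$ is preserved by the Cartier connection of $Z$, then $P$ descends, and \eqref{eq:gap} holds with $q/p$ in place of $q$. We may thus assume that either $q=1$, or the second fundamental form $TZ|_C\to P^\vee\otimes Q$ is nonzero.

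Let $M_a$ be the kernel of the evaluation map of $\cO_{\PP^N}(a)$. Then $TZ|_C$ is an extension of $TX|_C$ by a quotient of $M_a^{\oplus(n-1)}|_C$. The bundle $M_a(1)$ is globally generated, and so is $TX(h)$ for some $h\geq1$. Hence $\mu_{\min}(TZ|_C)\geq-h\deg C$, and $q\leq hn^2$. This bound does not depend on $a$. For a suitable $a$, the finitely many bundles $\Fr_q^*TX$ with $q\leq hn^2$ remain semistable on $C$ by \cite{MR1}. This contradicts \eqref{eq:gap}.
\end{proof}

\section{Formal discs in $X$}

Put $\Delta=\det(\partial F_i/\partial x_j)_{1\leq i\leq c,\ n<j\leq N}$. Choose the coordinates so that $U=\{x_0\Delta\neq0\}\subset X$ is not empty, and write
$$y=(x_1,\ldots,x_n)/x_0\,,\qquad \tilde y=(x_{n+1},\ldots,x_N)/x_0\,.$$
The functions $y$ are \'etale coordinates on $U$. A \emph{solution} over a $k$-algebra $R$ is a vector $x\in R^{N+1}$ with $F(x)=0$. The ideal generated by the entries of a vector $x$ will be denoted by $(x)$. As $X$ is smooth, there is an integer $C_0$ such that the $F_i$ and the $c\times c$ minors of $dF$ generate an ideal containing all forms of degree $C_0$. We will use two standard forms of Hensel's lemma.

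\begin{lemma}\label{lemm:hensel}
\mbox{}
\begin{enumerate}
\item Let $R$ be $t$-adically complete without $t$-torsion, and let $I\subset R$ be a closed ideal. Let $x\in R^{N+1}$ satisfy $t^a\in(x)$ and $F_i(x)\in t^bI$ for all $i$, where $b>2C_0a$. Then the image of $dF_x$ contains $t^{C_0a}R^c$, and there is a solution congruent to $x$ modulo $t^{b-C_0a}I$.
\item Let $x$ be a solution over a complete noetherian local ring $(R,\fm)$, and let $I\subset\fm$ be an ideal. If $x_1,\ldots,x_n$ are changed by elements of $\Delta(x)^2I$, then $x_{n+1},\ldots,x_N$ can be changed by elements of $\Delta(x)I$ so as to obtain a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the minors generate an ideal containing $t^{C_0a}$, so $dF_x\circ G=t^{C_0a}$ for some matrix $G$. Look for a solution $x+t^{b-C_0a}G\xi$. The equation becomes $\xi=-t^{-b}F(x)-t^{b-2C_0a}Q(\xi)$, where $Q$ has no terms of degree less than two, and it is solved by iteration. In (2) look for a correction $\Delta(x)\xi$. Using the adjugate of the matrix that defines $\Delta$, one again obtains an equation that is solved by iteration in $I^{\oplus c}$.
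\end{proof}

Let $x$ be a solution over a domain $R$, with $x_0\Delta(x)\neq0$. We put
$$W(x)=dy_x(\ker dF_x)\subset\Frac(R)^n\,.$$
For a set $J$ of $c+1$ indices, let $\theta_J(x)\in\ker dF_x$ be the vector of signed minors of the columns in $J$. The vectors $dy_x(\theta_J(x))$ generate a submodule of $W(x)$ that contains $\Delta(x)R^n$. Where $(x)$ is the unit ideal they generate $W(x)$, and there $W(x)$ is the pull-back of $TX$, written in the frame $\partial/\partial y_i$.

Let $\Gamma=\cO(U)[u_1,u_2,\ldots]$ be the ring of functions on the arc space of $U$; each $u_i$ is an $n$-tuple of variables. Let $\K$ be its fraction field, and $\Kp$ the perfect closure of $\K$. The \emph{generic arc} has affine coordinates $\gamma(z)\in\Gamma[[z]]^N$, of which the first $n$ are $u(z)=\sum_{i\geq0}u_iz^i$.

Fix $\nu\geq1$, and let $(\cO,\fm)$ be a complete noetherian local $\K$-algebra. Consider the solutions $x$ over $\cO[[z]]$ such that $x\equiv z^\nu(1,\gamma)$ modulo $\fm$, the entry $x_0$ is a monic polynomial of degree $\nu$, and
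\begin{equation}\label{eq:disc}
y=u(z)+e/x_0\,,\qquad\tilde y=v(z)+\tilde e/x_0\,.
\end{equation}
Here $e$ and $\tilde e$ are vectors of polynomials of degree $<\nu$, and $v$ is a vector of power series. Perform the Weierstrass division of $F_i(x)$ by $x_0^{d_i}$. Since $\Delta$ is invertible along $\gamma$, the vanishing of the quotients determines $v$ as a function of $x_0,e,\tilde e$. The remainders give $\nu\sum d_i$ equations, with coefficients in $\Gamma$. These solutions are therefore classified by a ring
$$\cA_\nu=\K[[x_0,e,\tilde e]]\big/\big(\textstyle\nu\sum d_i\text{ equations}\big)\,,$$
whose $(N+1)\nu$ variables are the coefficients of $x_0-z^\nu$, $e$ and $\tilde e$. The $\K$-algebra structure of $\cO$ serves only to name the regular part of $y$. Any solution that reduces to $z^\nu(1,\gamma)$ is, up to a unit, of the above form for a suitable such structure.

\begin{proposition}\label{prop:bubble}
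For some $\nu$, the coefficients of $e$ and $\tilde e$ are not all nilpotent in $\cA_\nu$.
\end{proposition}

\begin{proof}
We have $\dim\cA_\nu\geq\iota\nu$, while the locus $e=\tilde e=0$ has dimension $\nu$. This settles the case $\iota\geq2$. Assume that $\iota=1$, so that $\sum d_i=N$, and that the proposition fails. Then each $\cA_\nu$ is a complete intersection, finite and free over $\K[[x_0]]$. Let $\ell_\nu$ be its rank. We will bound $\ell_\nu$ from both sides.

Put $x_0=z^\nu$, and give weight $j$ to the coefficients of $z^{-j}$ in $e/x_0$ and $\tilde e/x_0$. The equations are the coefficients of $z^{-j}$ in $F_i(1,y,\tilde y)$, for $1\leq j\leq d_i\nu$. Such a coefficient has weighted order at least $j$. The length of a complete intersection is at least the product of the weighted orders divided by the product of the weights. Hence
\begin{equation}\label{eq:lower}
\ell_\nu\geq\frac{\prod_i(d_i\nu)!}{(\nu!)^N}\,,\qquad\text{so}\qquad\liminf_{\nu\to\infty}\ell_\nu^{1/\nu}\geq\prod_id_i^{d_i}\,.
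\end{equation}

Choose monomials that form a basis of $\cA_\nu$ over $\K[[x_0]]$. For a suitable nonzero $h_\nu\in\Gamma$, they generate the quotient of $\Gamma[1/h_\nu][[x_0,e,\tilde e]]$ by the equations, as a module over $\Gamma[1/h_\nu][[x_0]]$. This quotient is then free of rank $\ell_\nu$ and embeds in $\cA_\nu$. In particular $e$ and $\tilde e$ are nilpotent in it. Note that $h_\nu$ involves only finitely many of the $u_i$.

Let $C$ be a smooth projective curve of genus $g$. Let $\cM$ be an irreducible open subset of $\mathrm{Mor}(C,X)$ on which $H^1(C,f^*TX)=0$. Let $Q^+$ be the scheme of pairs $(L,x)$, where $L$ is a line bundle on $C$ and $x\in\PP(H^0(C,L)^{N+1})$ satisfies $F(x)=0$. It contains $Y^+=\cM\times\mathrm{Sym}^\nu C$, a pair $(f,D)$ being regarded as the map $f$ with base divisor $D$.

We claim the following. Let $D=\sum\nu_jb_j$, and assume that the arc of $f$ at $b_j$, in some local coordinate, lies in $U$ and satisfies $h_{\nu_j}\neq0$. Then near $(f,D)$ the scheme $Q^+$ is Cohen--Macaulay and supported on $Y^+$, with multiplicity $\prod\ell_{\nu_j}$.

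To see this, consider the deformations of $f|_{C\setminus D}$, together with deformations $x_{0,j}$ of the monomials $z^{\nu_j}$, such that the polar part of $y$ at $b_j$ has the form $e_j'/x_{0,j}$. Since $H^1(C,f^*TX)=0$, they are classified by a power series ring $\cB$. Its variables are coordinates on $H^0(C,f^*TX)$ and the coefficients of the $x_{0,j}$ and the $e'_j$. Pull back the free algebras of the previous paragraph along the regular parts of $y$ at the $b_j$, and take their tensor product. This is a free $\cB$-algebra of rank $\prod\ell_{\nu_j}$ whose reduction is $\cB$. The completed local ring of $Q^+$ is its quotient by the equations $e_j'=e_j$. The $e_j$ are nilpotent, and the $e'_j$ are part of a regular system of parameters of $\cB$. This proves the claim.

Take the map of Proposition \ref{prop:curve} and compose it with a high power of Frobenius. We obtain spaces $\cM$ of positive dimension whose members have Zariski dense jets, of any prescribed order, at a given point $b$. For each $\nu$, apply the claim to such an $\cM$, once with $D=\nu b$ and once with $D$ general. Since $Y^+$ is irreducible, we get $\ell_\nu=\ell_1^\nu$. By \eqref{eq:lower}, we conclude that $\ell_1\geq\prod d_i^{d_i}$.

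Now fix one $\cM$ whose general member satisfies $h_1\neq0$ at general points, let $m$ be the degree of its members, and let $\nu$ grow. The map $Y^+\to\Pic C$ is smooth. So for a general $L$ of degree $m+\nu$, the fiber $Y$ of $Y^+$ is a component of the fiber $Q$ of $Q^+$, with multiplicity $\ell_1^\nu$. The scheme $Q$ is cut out in a projective space by $d_i(m+\nu)+1-g$ equations of degree $d_i$, for $1\leq i\leq c$. The variety $Y$ is a $\PP^{\nu-g}$-bundle over $\cM$. Its dimension $m+n(1-g)+\nu-g$ is the expected dimension of $Q$. B\'ezout's inequality \cite[\S12.3]{Fu} gives
$$\ell_1^\nu\,\deg\overline Y\leq\text{const}\cdot\Big(\prod d_i^{d_i}\Big)^\nu\,,$$
so $\deg\overline Y$ is bounded. But $Y$ contains two disjoint linear spaces of dimension $\nu-g$. Its codimension in its linear span is thus at least $\nu-g+1-\dim\cM$, and its degree exceeds this number. This is a contradiction.
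\end{proof}

Fix the least $\nu$ as in Proposition \ref{prop:bubble}, and a minimal prime $\fp\subset\cA_\nu$ that does not contain all the coefficients of $e$ and $\tilde e$. Let $O$ be the completed local ring of the normalized blow-up of $\Spec\cA_\nu/\fp$ in its closed point, at a generic point of the exceptional divisor. It is a discrete valuation ring whose residue field $\kappa$ is finitely generated over $\K$. Choose a coefficient field and a uniformizer $\tau$, and put
$$R=O[[z]]=\kappa[[z,\tau]]\,.$$
The resulting solution $\bx$ over $R$ will be called the \emph{bubble}, and its $y$-coordinates will be denoted by $\by$. By the minimality of $\nu$, the entries of $\bx$ have no common factor. Hence $(\bx)$ contains a power of $\tau$.

\section{Tangent bundle along the bubble}\label{sec:bubble}

Let $\partial_i$ denote the $i$-th Hasse derivative with respect to $z$. The jets of the bubble define a homomorphism
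$$\jmath:\K\longrightarrow R_{(\tau)}\,,\qquad u_i\longmapsto\partial_i\by\,.$$
Its reduction $\bar\jmath$ modulo $\tau$ takes values in $\kappa[[z]]$, and the constant term of $\bar\jmath(h)$ is $h$.

A \emph{lattice} is a finitely generated $R[1/\tau]$-submodule $W\subset\Frac(R)^n$ of rank $n$. Choose a distinguished polynomial $a(z)$, of degree $d$ say, with $aR[1/\tau]^n\subset W\subset a^{-1}R[1/\tau]^n$. Then $V=W/aR[1/\tau]^n$ is a subspace of the $\kappa((\tau))$-vector space with basis $a^{-1}z^j\be_i$, where $0\leq j<2d$ and $1\leq i\leq n$. Put $\deg W=\dim V-nd$. For $S\subset\{1,\ldots,n\}$, let $\deg_SW$ be the degree of the projection of $W$ to the coordinates in $S$.

Let $p_I$ be the Pl\"ucker coordinates of $V$. Define $\lambda(I)\in\mathbb Z^n$ by letting $\lambda_i(I)+d$ be the number of basis vectors in $I$ that involve $\be_i$. Let $\chi(I)$ be the sum of the exponents $j$ that occur in $I$. The same notation applies to $\kappa[[z]]$-lattices in $\kappa((z))^n$, with $a=z^d$. Choosing $I$ greedily, we see that for $\xi\in\mathbb R^n_{\geq0}$,
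\begin{equation}\label{eq:greedy}
\max_{p_I\neq0}\ \scal{\lambda(I),\xi}=\int_0^\infty\deg_{\{i\,:\,\xi_i>s\}}W\ ds\,.
\end{equation}
For $\omega\in\mathbb R^n$ put
$$\varphi_W(\omega)=\max_{p_I\neq0}\big(\scal{\lambda(I),\omega}-\ord_\tau p_I\big)\,.$$
Give $\tau^l\be_i$ the weight $l-\omega_i$. Let $\ini_\omega W\subset\kappa((z))^n$ be the lattice spanned by the terms of lowest weight of the vectors of $W$, with $\tau$ then set equal to $1$. Its nonzero Pl\"ucker coordinates are the leading coefficients of those $p_I$ that attain the maximum. So the function $\varphi_W$ is convex, and for $\xi\geq0$ we have two facts:
\begin{itemize}
\item its slope at infinity in the direction $\xi$ is \eqref{eq:greedy} for $W$;
\item its derivative at $\omega$ in the direction $\xi$ is \eqref{eq:greedy} for $\ini_\omega W$.
\end{itemize}

We also allow lattices defined over $R^{1/q}$. Degrees and the function $\varphi_W$ are then divided by $q$. The formation of $\ini_\omega W$ commutes with increasing $q$, so degrees and $\varphi_W-\varphi_W(0)$ do not depend on $q$.

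Let $H\subset\GL_n$ be the block diagonal subgroup attached to a partition of $\{1,\ldots,n\}$. A lattice $W$ is called \emph{$(H,\mu)$-positive} if
$$\deg_S\big(\jmath(g)W\big)\geq\mu\,|S|\qquad\text{for all }g\in H(\Kp)\text{ and all }S\,.$$
For lattices in $\kappa((z))^n$ we use the same definition, with $\bar\jmath$ in place of $\jmath$.

\begin{proposition}\label{prop:positive}
The lattice $W=W(\bx)[1/\tau]$ is $(\GL_n,1/n)$-positive.
\end{proposition}

\begin{proof}
We first show that the jet map $\Spec R[1/\tau]\to J_lX$ avoids every closed subset $\Sigma$ of codimension at least two. Evaluate equations for the cone over $\Sigma$ on the jets of the universal solution over $\cA_\nu[[z]]$. This gives an ideal $\mathfrak a$, which defines the preimage of $\Sigma$ wherever $(x)$ is the unit ideal. The reduction of $\mathfrak a$ modulo the maximal ideal of $\cA_\nu$ is nonzero, because $\gamma$ is generic. So $M=\cA_\nu[[z]]/\mathfrak a$ is a finite $\cA_\nu$-module, and we must show that $M_\fp=0$.

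Take variables $s=(s_{J,i})$, with $0\leq i\leq l$. For $L$ large, Lemma \ref{lemm:hensel}(1) gives a solution over $O[[s]][[z]]$ that is congruent to
$$\bx+\tau^L\sum s_{J,i}\,z^i\,\theta_J(\bx)$$
modulo $(s)^2$. It is classified by a homomorphism $\cA_\nu\to O[[s]]$. The kernel is a prime contained in $\fp$, hence equal to $\fp$. It therefore suffices to show that $M\otimes\kappa((\tau))[[s]]$ is a torsion module.

This ring is a finite product of quotients of rings $\widehat R_{z_0}[[s]]$, where $z_0$ is a closed point of $\Spec R[1/\tau]$. The vectors $z^i\theta_J(\bx)$ span the $l$-jets of sections of $TX$ at $z_0$. So the jet map $\Spec\widehat R_{z_0}[[s]]\to J_lX$ is a submersion in the $s$-directions, and hence flat. The preimage of $\Sigma$ thus has codimension at least two. Its dimension is less than the number of variables $s$, as required.

Now let $g\in\GL_n(\K^{1/q})$ and $|S|=r\geq1$. The $q$-th powers of the minors of the rows in $S$ define a rational section $\eta$ of $\pi^*\bigwedge^r\Fr_q^*\Omega_X$ on some $J_lX$. Since $\Pic J_lX=\Pic X$, we can write $\eta=h\,\eta_0/x_0^m$. Here $h\in\K^\times$, and $\eta_0$ is a section of $\pi^*\big((\bigwedge^r\Fr_q^*\Omega_X)(m)\big)$ that vanishes in codimension at least two. By the first part, $\eta$ maps the $r$-th exterior power of the Frobenius pull-back of $W$ onto $\jmath(h)\,\bx_0^{-m}R[1/\tau]$. This module has degree $m\nu$, because $\bar\jmath(h)$ is a unit of $\kappa[[z]]$. By Proposition \ref{prop:semistable}, we get $\deg_S(\jmath(g)W)=m\nu/q\geq r/n$.
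\end{proof}

Positivity can be lost on reduction modulo $\tau$. The following lemma restores it by rescaling a suitable frame. Its proof uses only that $\jmath:\K\to R_{(\tau)}$ is a homomorphism whose reduction takes values in $\kappa[[z]]$.

\begin{lemma}\label{lemm:balance}
Let $W$ be an $(H,\mu)$-positive lattice, and let $\varepsilon>0$. There are $g\in H(\Kp)$ and $\omega\in\mathbb Q^n_{\geq0}$ such that $\ini_\omega(\jmath(g)W)$ is $(H_\omega,\mu-\varepsilon)$-positive, where $H_\omega$ is the centralizer of $\diag(\omega)$ in $H$.
\end{lemma}

\begin{proof}
A pair $(g,\omega)\in H(\Kp)\times\mathbb R^n$ defines a filtration of the space of linear forms on $(\Kp)^n$, in which the $i$-th row of $g$ has weight $\omega_i$. These filtrations form the vectorial building of $H(\Kp)$. It is a complete $\mathrm{CAT}(0)$ space, in which any two points lie in a common apartment $\{g\}\times\mathbb R^n$; see \cite[II.3.14, II.10A]{BH}. Let $\cF$ be the closed convex subset where $\omega\geq0$, and let $|\xi|$ denote the distance from $\xi$ to the origin. Put
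$$\psi(g,\omega)=\varphi_{\jmath(g)W}(\omega)-\varphi_{\jmath(g)W}(0)-\mu\sum\omega_i\,.$$

This depends only on the filtration. Indeed, suppose that $g$ is replaced by $hg$, where $h$ lies in the parabolic subgroup defined by $\omega$. For $s>0$, the lattice $\ini_{s\omega}(\jmath(g)W)$ is then multiplied by $\bar\jmath(h_0)$, where $h_0\in H_\omega$ is the Levi part of $h$. As $\bar\jmath(h_0)$ is invertible over the power series ring, the derivative of $\psi$ along the ray through $\omega$ is unchanged. So $\psi$ is a function on $\cF$, and it is convex because it is convex on each apartment.

The same observation shows that the directional derivatives of $\psi$ at a point $\xi$ are bounded, uniformly over the apartments through $\xi$. Hence there is a constant $C_\xi$ with
$$\psi(\xi')\geq\psi(\xi)-C_\xi\,d(\xi,\xi')\qquad\text{for all }\xi'\,.$$
In particular $\psi$ is lower semicontinuous. Since $W$ is $(H,\mu)$-positive, the slope at infinity of $\psi$ is nonnegative along every ray from the origin.

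We claim that the finite number $b=\limsup_{|\xi|\to\infty}\big(-\psi(\xi)/|\xi|\big)$ is $\leq0$. Suppose that $b>0$. Choose $\xi_j$ with $|\xi_j|\to\infty$ and $b_j=-\psi(\xi_j)/|\xi_j|\to b$, and put $\xi_j^0=\xi_j/|\xi_j|$. Let $m_{ij}$ be the midpoint of $\xi_i^0$ and $\xi_j^0$, and let $s=\min(|\xi_i|,|\xi_j|)$. Convexity gives
$$\psi(s\,m_{ij})\leq-s(b_i+b_j)/2\,.$$
Thus $|s\,m_{ij}|\to\infty$, and the definition of $b$ forces $|m_{ij}|\to1$. By the parallelogram law in a common apartment, the sequence $\xi_j^0$ is Cauchy. By convexity and semicontinuity, its limit $\xi^0$ satisfies $\psi(s\xi^0)\leq-bs$ for all $s>0$. This contradicts the nonnegativity of the slopes at infinity.

It follows that $\psi+\varepsilon|\cdot|$ is convex, lower semicontinuous and coercive. It therefore attains its minimum on $\cF$ \cite[Section 2.2]{Ba}, say at $(g,\omega)$. Let $h\in H_\omega(\Kp)$, and differentiate in the apartment of $hg$, in the direction of the indicator vector of $S$. We obtain
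$$\deg_S\big(\bar\jmath(h)\ini_\omega(\jmath(g)W)\big)-\mu|S|+\varepsilon|S|^{1/2}\geq0\,.$$
Finally, $\ini_\omega(\jmath(g)W)$, the group $H_\omega$ and the condition $\omega\geq0$ are determined by finitely many rational affine equalities and strict inequalities in $\omega$. So $\omega$ may be taken rational.
\end{proof}

If $x$ is a solution, then $x^q=(x_0^q,\ldots,x_N^q)$ is a solution of the equations of the Frobenius twist $X^{(q)}$. The symbols $W(x^q)$ and $\theta_J(x^q)$ will refer to these equations.

\begin{proposition}\label{prop:frame}
For all large $q$ there are $g\in\GL_n(\K)$, vectors $\omega,\omega'\in\mathbb Q^n_{\geq0}$, a number $\mu>0$ and a lattice $\Lambda_0\subset\kappa((z))^n$ with the following properties.
\begin{enumerate}
\item Let $p_I$ be the Pl\"ucker coordinates of $\jmath(g)W(\bx^q)[1/\tau]$. The nonzero Pl\"ucker coordinates of $\Lambda_0$ are the leading coefficients of those $p_I$ for which the pair
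$$\big(\ord_\tau p_I-\scal{\lambda(I),\omega}\,,\ \chi(I)-\scal{\lambda(I),\omega'}\big)$$
is lexicographically minimal.
\item We have $\deg_S(h\Lambda_0)\geq\mu|S|$ for all $S$ and all $h\in\GL_n(\Kp)$ that commute with $\diag(\omega)$ and $\diag(\omega')$. Here $h$ acts as a constant matrix.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemm:balance} to the lattice $W$ of Proposition \ref{prop:positive}. We get $g$ and $\omega$ such that $\Lambda=\ini_\omega(\jmath(g)W)$ is $(H_\omega,1/2n)$-positive.

Now substitute $\tau z$ for $z$ in $\Lambda$ and in $\bar\jmath$. This gives a lattice $W'$ over $R[1/\tau]$ and a homomorphism $\jmath'$, with respect to which $W'$ is $(H_\omega,1/2n)$-positive. The reduction of $\jmath'$ is the inclusion $\K\subset\kappa$. Up to a common factor, the substitution multiplies the $I$-th Pl\"ucker coordinate by $\tau^{\chi(I)}$.

Apply Lemma \ref{lemm:balance} to $W'$ and $\jmath'$, with $\varepsilon=1/4n$, to get $g'\in H_\omega(\Kp)$ and $\omega'$. Replace $g$ by $g'g$, and let $\Lambda_0=\ini_{\omega'}(\jmath'(g')W')$. All these data are defined over $q$-th roots when $q$ is large. Transport them by the $q$-th power map, which multiplies the weights and the degrees by $q$.
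\end{proof}

Let $k'$ be an algebraic closure of $\kappa$, and let $r$ be a common denominator of the entries of $\omega$ and $\omega'$. A \emph{conjugate} of $\Lambda_0$ is a lattice
$$\diag(\zeta^{r\omega})\,\sigma(\Lambda_0)\subset k'((z))^n\,,$$
where $\zeta\in k'^\times$ and $\sigma:\kappa\to k'$ is a $\K$-embedding. Given lattices $\Lambda_j$ and distinct points $b_j\in k'$, we can modify the trivial bundle of rank $n$ on $\PP^1_{k'}$ by replacing its completed stalk at $b_j$ with $\Lambda_j(z-b_j)$.

\begin{lemma}\label{lemm:hecke}
For every $M$ there are distinct points $b_1,\ldots,b_m$ and conjugates $\Lambda_1,\ldots,\Lambda_m$ such that the modified bundle is a sum of line bundles of degree at least $M$.
\end{lemma}

\begin{proof}
Let $Y_1,\ldots,Y_h$ be the irreducible components of the closure of the set of conjugates in the Grassmannian. Let $P\subset k'(z)^n$ be a subspace. For $(\Lambda,b)\in Y_\alpha\times\mathbb A^1$, intersect $\Lambda(z-b)$ with the completion of $P$ at $b$, and take the degree of this lattice relative to the one cut out by $k'[[z-b]]^n$. Let $\delta(P)$ be the average over $\alpha$ of the generic value of this degree. The function $\delta$ takes finitely many values, and
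$$\delta(P+P')+\delta(P\cap P')\geq\delta(P)+\delta(P')\,.$$
So there is a unique largest subspace $P_0$ that maximizes $\delta(P)-\mu\dim P$.

By uniqueness, $P_0$ is invariant under the translations of $z$, so it is constant. It is also invariant under $\mathrm{Aut}(k'/\K)$, so it is defined over $\Kp$, and it is invariant under the matrices $\diag(\zeta^{r\omega})$. By Proposition \ref{prop:frame}(1), multiplying a conjugate by $\diag(\zeta^{r\omega'})$ has the same effect as rescaling $z$. Rescaling $z$ preserves constant subspaces and degrees, so $P_0$ is invariant under $\diag(\zeta^{r\omega'})$ as well. Proposition \ref{prop:frame}(2) now applies to the quotient by $P_0$, and shows that the whole space is also a maximizer. Therefore
\begin{equation}\label{eq:delta}
\delta(k'(z)^n)-\delta(P)\geq\mu\codim P\qquad\text{for all }P\,.
\end{equation}

Suppose that we have constructed a modified bundle $E=\bigoplus\cO(a_i)$, with $a_1\geq\cdots\geq a_n$. Filter it by the partial sums. Modify it at $h$ further general points, using one general conjugate from each $Y_\alpha$. The new bundle is filtered with quotients $\cO(a_i+\delta_i)$. The $|\delta_i|$ are bounded by a constant $C$ independent of $E$, and \eqref{eq:delta} gives $\sum_{i>s}\delta_i\geq\mu(n-s)$ for all $s$.

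For small $\vartheta>0$ put $\Psi(E)=\sum\exp(-\vartheta a_i)$. The splitting type of the new bundle is majorized by $(a_i+\delta_i)$. By convexity and summation by parts, its value of $\Psi$ is at most
$$\sum_i\exp(-\vartheta a_i)\,(1-\vartheta\delta_i+\vartheta^2C^2)\leq(1-\vartheta\mu+\vartheta^2C^2)\,\Psi(E)\,.$$
Fix $\vartheta$ so that the last factor is less than $1$, and repeat the construction. Then $\Psi\to0$, so $a_n\to\infty$.
\end{proof}

\section{The main result}

From now on our only hypotheses are the following.

\begin{assumption}
The field $k$ is algebraically closed of positive characteristic, and $X\subset\PP^N_k$ is a smooth complete intersection of positive dimension whose degrees satisfy $d_1+\cdots+d_c\leq N$.
\end{assumption}

\begin{Mtheorem}
Under this assumption, $X$ contains a very free rational curve. In other words, $X$ is separably rationally connected.
\end{Mtheorem}

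Linear equations can be discarded. Projective spaces, conics and del Pezzo surfaces are rational. We may therefore assume that $X$ is as in Section \ref{sec:tangent}. Having a very free curve is insensitive to extension of the algebraically closed base field. So it is enough to find one on some twist $X^{(q)}$, over some extension of $k$.

We construct the two discs separately and then join them. Let $O'$ denote a discrete valuation ring that is finite over $k'[[t]]$, and put $w=1/z$. Let $R_0$ and $R_1$ be the $t$-adic completions of $O'[z]$ and $O'((w))$, and let $R_\infty=O'[[w]]$. Both $R_0$ and $R_\infty$ are subrings of $R_1$. The \emph{order} of an element of $R_\infty$ is the order in $w$ of its image in $k'[[w]]$. A point $(y,\tilde y)\in U(R_1)$ will be called \emph{admissible} if
$$(y,\tilde y)\equiv\gamma(0)\pmod t\qquad\text{and}\qquad y\in u(tz)+twR_\infty^n\,.$$

\begin{proposition}\label{prop:inner}
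Let $q$ be as in Proposition \ref{prop:frame}. There is a constant $C_1$ such that for every $M$ one can find a ring $O'$ and a solution $x$ over $R_0$ with the following properties:
\begin{enumerate}
\item $x_0$ is a monic polynomial, and $x$ defines an admissible point;
\item $t^{C_1}\in(x^q)$;
\item $t^{C_1}R_1^n\subset W(x^q)+fR_\infty^n$ for every $f\in R_\infty$ of order at most $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the constants.} The matrix $g$ of Proposition \ref{prop:frame} involves only the jets of order at most some $l$. Choose a distinguished polynomial $a\in O[z]$ such that $\bx_0$, $\Delta(\bx)$, $\det\jmath(g)$ and the images under $\jmath$ of denominators for $g$ are units in $R[1/a]$.

For $L$ large, the following holds for every local homomorphism from $R$ to a complete noetherian local domain $(R',\fm)$ in which $a\neq0$.
\begin{itemize}
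\item[$(*)$] Change $\by,\partial_1\by,\ldots,\partial_l\by$ by arbitrary elements of $a^L\fm$. The new value of $y$ belongs to a solution $x$ with $x_0=\bx_0$. Moreover the ideal $(x)$, and the module generated by the vectors $g\cdot dy(\theta_J(x^q))$, where $g$ is evaluated on the new jets, are the same as before the change.
\end{itemize}
Indeed, the solution is given by Lemma \ref{lemm:hensel}(2). The generators of the ideal and of the module change by multiples of elements of $a^{L-C}\fm$, with $C$ independent of $L$. The ideal and the module contain all multiples of a fixed power of $a$, so Nakayama's lemma applies.

Put $h=a^{L+l}$ and $M_0=\deg h$. Fix an integer $A>\nu+M_0+l$. We take it larger than the degree of the polynomial used to define the $p_I$ in Proposition \ref{prop:frame}. We also take it so large that the lexicographic minimum of the pairs $(\alpha,\beta)$ occurring there is the minimum of $A\alpha+\beta$. Put $\Omega=A\omega+\omega'$, and fix an integer $\rho>\max\Omega_i$. None of these choices depends on $M$.

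Now apply Lemma \ref{lemm:hecke} to the integer $M+\rho$. It gives points $b_j$, conjugates $\Lambda_j=\diag(\zeta_j^{r\omega})\sigma_j(\Lambda_0)$, and a bundle $E$.

\emph{Step 2: gluing the bubbles.} Lift a transcendence basis of $\kappa/\K$ to $O$. It generates a field $\K\subset\K'\subset O$, and $O$ is finite and free over $\K'[[\tau]]$. Let $u'_j(z)$ be a vector of $n$ polynomials of degree $<M_0$ with indeterminate coefficients. Define a homomorphism $\K'[[\tau]]\to k'[[t,u_j']]$ by
$$u(z)\longmapsto u(tb_j+z)+u'_j(z)\,,\qquad\tau\longmapsto\zeta_j^rt^A\,,$$
and by $\sigma_j$ on the transcendence basis. Let $\cB_j$ be the local factor of $O\otimes_{\K'[[\tau]]}k'[[t,u'_j]]$ determined by $\sigma_j$. Let $\cB$ be the completed tensor product of the $\cB_j$ over $k'[[t]]$. It is local, and finite and free over $k'[[t,u'_1,\ldots,u'_m]]$.

Pull back the bubble along $O\to\cB_j$ and $z\mapsto t(z-b_j)$. The polynomials $\bx_0$ and $h$ become $t^\nu x_{0,j}$ and $t^{M_0}h_j$. Here $x_{0,j}$ and $h_j$ are monic, and congruent to powers of $z-b_j$ modulo $t$. By \eqref{eq:disc}, the vector $\by$ becomes
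$$y_j=u(tz)+u_j'\big(t(z-b_j)\big)+\epsilon_j\,,$$
where $x_{0,j}\epsilon_j$ is a vector of polynomials of degree $<\nu$ divisible by $t^{A-\nu}$. We impose the conditions
\begin{equation}\label{eq:match}
u_j'\big(t(z-b_j)\big)\equiv\sum_{i\neq j}\epsilon_i\pmod{h_j}\qquad\text{in }\cB[[z-b_j]]^n\,.
\end{equation}
By Weierstrass division, they equate each coefficient of each $u_j'$ to an element of $t\cB$. So the quotient of $\cB$ by these equations has dimension at least one, and is Artinian modulo $t$. It therefore has a local homomorphism to a ring $O'$. Enlarge $O'$ so that it contains $t^{1/r}$, and put
$$x_0=\prod_jx_{0,j}\,,\qquad y=u(tz)+\sum_j\epsilon_j\,.$$

Away from the $b_j$, Hensel's lemma gives a unique $\tilde y$ such that $(y,\tilde y)$ is a point of $X$ congruent to $\gamma(0)$ modulo $t$. In $R_{b_j}=O'[[z-b_j]]$, condition \eqref{eq:match} shows that $y-y_j$ is divisible by $t^{A-\nu}h_j$. Hence the vectors $t^{-i}\partial_iy$, for $i\leq l$, differ from the images of the $\partial_i\by$ by elements of $a^L\fm$, and $(*)$ applies. It shows that $x_0\tilde y$ is regular at $b_j$. So $x=x_0(1,y,\tilde y)$ is a solution over $R_0$, and (1) holds.

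By $(*)$ again, $(x)R_{b_j}$ contains the image of $(\bx)$. At the other closed points of $\Spec R_0$ the entry $x_0$ is a unit. This gives (2), with an exponent $C_2$ that does not depend on $M$.

\emph{Step 3: the special fiber.} Evaluate $g$ on the jets $(y,\tilde y,t^{-1}\partial_1y,\ldots,t^{-l}\partial_ly)$, and put
$$G=\diag(t^{-\Omega})\,g\,,\qquad\cW=\big(G\cdot W(x^q)[1/t]\big)\cap R_1^n\,.$$
This is a reflexive module over the regular two-dimensional ring $R_0$, so it is projective. Its formation commutes with completion at closed points.

At a point $b$ different from the $b_j$, the jets reduce to the $u_i$, the matrix $g$ is invertible, and the completion of $\cW$ is $R_b^n$. At $b_j$, statement $(*)$ shows that $gW(x^q)[1/t]$ is the base change of $\jmath(g)W(\bx^q)[1/\tau]$. So, up to a common factor, the $I$-th Pl\"ucker coordinate of $GW(x^q)[1/t]$ is the image of $p_I$ times $t^{\chi(I)-\scal{\lambda(I),\Omega}}$. Its order in $t$ is
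$$A\big(\ord_\tau p_I-\scal{\lambda(I),\omega}\big)+\chi(I)-\scal{\lambda(I),\omega'}\,.$$
Its leading coefficient is $\sigma_j(\bar p_I)\,\zeta_j^{r\ord_\tau p_I}$, where $\bar p_I$ is the leading coefficient of $p_I$. By the choice of $A$, the reduction of $\cW$ at $b_j$ is therefore $\Lambda_j(z-b_j)$. We conclude that the reduction of $\cW$ is $H^0(\mathbb A^1,E)$. Since $H^1(\PP^1,E(-M-\rho))=0$, we have
\begin{equation}\label{eq:onto}
H^0(\mathbb A^1,E)+w^{M+\rho}\,k'[[w]]^n=k'((w))^n\,.
\end{equation}

\emph{Step 4: the point at infinity.} The jets of $y$, and hence the entries of $g^{-1}$, are power series in $t/w$ with coefficients in $R_\infty$. So there is a matrix $G'$ over $R_\infty$ with $G'\equiv w^\rho g^{-1}$ modulo $t^\rho$. Let $f\in R_\infty$ have order at most $M$. The matrix $fGG'\diag(t^\Omega)$ has entries in $R_1$, and the same reduction as the scalar matrix $fw^\rho$. By \eqref{eq:onto} and completeness,
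$$R_1^n=\cW+fGG'\diag(t^\Omega)R_\infty^n\,.$$
Multiplying by $G^{-1}$, we get
$$t^\rho R_1^n\subset\big(W(x^q)[1/t]\cap R_1^n\big)+fR_\infty^n\,.$$

It remains to clear the denominators in $t$. Write $x'=x^q$. Let $\xi\in R_0[1/t]^{N+1}$ lie in the kernel of the Jacobian at $x'$, and assume that $dy(\xi)\in R_1^n$. Since $x'_0$ and $\Delta(x')$ are units in $R_1$, all the elements $x'_i\xi_j-x'_j\xi_i$ lie in $R_1\cap R_0[1/t]=R_0$. Write $t^{C_2}=\sum\alpha_ix_i'$. Then $t^{C_2}\xi-(\sum\alpha_i\xi_i)x'$ has entries in $R_0$, lies in the same kernel, and is mapped by $dy$ to $t^{C_2}dy(\xi)$. So the proposition holds with $C_1=C_2+\rho$.
\end{proof}

The second disc is provided by an approximation theorem of Runge type. It uses only the rational chain connectedness of $X$, which holds in every characteristic \cite[V.2.13]{Ko1}.

\begin{proposition}\label{prop:outer}
For all large $q$ and every $B\geq1$ there is an integer $M'$ with the following property. For every $O'$ and every admissible point $(y,\tilde y)$, there are a solution $x_\infty$ over $R_\infty$ of the equations of $X^{(q)}$ and a unit $\lambda\in R_1^\times$ such that
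$$x_\infty\equiv\lambda\cdot(1,y^q,\tilde y^q)\pmod{t^B}\,,$$
the ideal $(x_\infty)$ contains a power of $t$, and $\Delta(x_\infty)$ has order at most $M'$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the polynomial ring over $k'$ in $n$-tuples of variables $\alpha_1,\alpha_2,\ldots$. Put
$$\mathcal R=\mathcal P[[w,t]]\subset\mathcal R'=\mathcal P((w))[[t]]\,.$$
It suffices to treat, with these rings in place of $R_\infty\subset R_1$, the universal admissible point, for which $y=u(t/w)+t\sum\alpha_iw^i$. Indeed every admissible point is a specialization of it. The reduction of a unit of $\mathcal R'$ modulo $t$ has its leading coefficient in $k'^\times$, so specialization preserves the orders of $\lambda$ and $\Delta(x_\infty)$.

The universal point is a homomorphism $k(X)\to\mathcal R'$. The generic point of $X$ is joined to a $k$-point by a chain of maps $\PP^1\to X$ defined over a finite extension $\mathbb L$ of $k(X)$. Let $\mathbb L_s$ be the separable closure of $k(X)$ in $\mathbb L$, and take $q$ so large that $\mathbb L^q\subset\mathbb L_s$. By Hensel's lemma our homomorphism extends to $\mathbb L_s$. Raising the coefficients of the chain to the $q$-th power, we obtain a chain on $X^{(q)}$ that joins a $k$-point to $(1,y^q,\tilde y^q)$, and is defined over the subfield $\mathbb L_s\subset\mathcal R'$. In the rest of the proof, $F$ denotes the equations of $X^{(q)}$.

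Call a solution $P$ over $\mathcal R'$ \emph{approximable} if for every $B$ there are a solution $x$ over $\mathcal R$ and a unit $\lambda\in\mathcal R'^\times$ such that $(x)$ contains a power of $t$ and $x\equiv\lambda P$ modulo $t^B$. A $k$-point is approximable. A link of the chain is a vector $\phi(\alpha,\beta)$ of binary forms of some degree $D$, with $F(\phi)=0$ and $\alpha^{D'}\in(\phi)$ for some $D'$. It is enough to show that $\phi(0,1)$ is approximable if $\phi(1,0)$ is.

Let $b\geq1$ be the required precision. Take $B>2C_0bD'+b$, and choose $x\equiv\lambda\phi(1,0)$ modulo $t^B$, with $t^a\in(x)$. Replace the constant term of the polynomial $\lambda\phi(t^b,\beta)$ by $t^{bD}x$. The entries of the result generate an ideal containing $t^{bD'}$, and its image under $F$ is divisible by $t^B\beta$. Apply Lemma \ref{lemm:hensel}(1) in the $t$-adic completion of $\mathcal R'[\beta]$, with $I=(\beta)$. We get a solution $\hat\phi(\beta)$ with
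$$\hat\phi(0)=t^{bD}x\,,\qquad\hat\phi\equiv\lambda\beta^D\phi(0,1)\pmod{t^b}\,,\qquad t^{bD'}=\sum\gamma_i(\beta)\hat\phi_i(\beta)$$
for suitable $\gamma_i$.

Put $a'=a+b(D+D')$, and take $J>2C_0a'+b$. Modulo $t^J$, the $\hat\phi_i$ and the $\gamma_i$ are polynomials in $\beta$ with coefficients in $w^{-s}\mathcal R$, for some $s\geq1$. Substitute $\beta=w^{2s}$. Then $\hat\phi(w^{2s})$ is congruent modulo $t^J$ to a vector $x'\in\mathcal R^{N+1}$ such that
$$F(x')\equiv0\pmod{t^J}\,,\qquad x'\equiv t^{bD}x\pmod{w^s}\,,\qquad w^st^{bD'}\in(x')+t^J\mathcal R\,.$$
The second relation gives $t^{a+bD}\in(x')+w^s\mathcal R$. With the third, it gives $t^{a'}\in(x')+t^J\mathcal R$, so $t^{a'}\in(x')$. By Lemma \ref{lemm:hensel}(1), there is a solution over $\mathcal R$ congruent to $x'$ modulo $t^{J-C_0a'}$. Its ideal contains $t^{a'}$, and it is congruent to $\lambda w^{2sD}\phi(0,1)$ modulo $t^b$.
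\end{proof}

It remains to join the two discs.

\begin{lemma}\label{lemm:final}
For $q$ large, $X^{(q)}$ contains a very free rational curve defined over the fraction field of some $O'$.
\end{lemma}

\begin{proof}
The order of the choices matters. First fix $q$ as in Propositions \ref{prop:inner} and \ref{prop:outer}. This determines $C_1$. Put $C=(C_0+1)C_1$ and $B=2C+1$, and let $M'$ be given by Proposition \ref{prop:outer}. Then apply Proposition \ref{prop:inner} with $M=2M'+2$. Finally apply Proposition \ref{prop:outer} to the resulting admissible point, to get $x_\infty$.

We now write $X$ for $X^{(q)}$ and $F$ for its equations, and we write $x$ for the $q$-th power of the solution over $R_0$. Put $f=\Delta(x_\infty)^2$, so that $fw^2$ has order at most $M$. For $\xi\in tR_0^{N+1}$ and $\eta\in R_\infty^n$, let
$$\Xi(\xi,\eta)=\big(F(x+\xi)\,,\ y(x+\xi)-y(x_\infty)-fw^2\eta\big)\in R_0^c\times R_1^n\,.$$
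The value $\Xi(0,0)$ is divisible by $t^B$. By Lemma \ref{lemm:hensel}(1) and Proposition \ref{prop:inner}, the image of the linear part of $\Xi$ on $R_0^{N+1}\times R_\infty^n$ contains $t^C(R_0^c\times R_1^n)$. The higher terms have integral coefficients, because $x_0$ is a unit in $R_1$.

Newton's method therefore applies. An error divisible by $t^b$, with $b>2C$, is replaced by one divisible by $t^{2b-2C}$. At each step the linear part changes by a multiple of $t^{C+1}$, so its image still contains $t^C(R_0^c\times R_1^n)$. We obtain a zero $(\xi,\eta)$ of $\Xi$ that is divisible by $t^{C+1}$.

Put $x'=x+\xi$. By Lemma \ref{lemm:hensel}(2), applied with $I=t\,x_{\infty,0}R_\infty$, there is a solution $x'_\infty$ over $R_\infty$ with $y(x'_\infty)=y(x_\infty)+fw^2\eta$. It satisfies $(x'_\infty)=(x_\infty)$, and $\Delta(x'_\infty)$ is a unit multiple of $\Delta(x_\infty)$. The solutions $x'$ and $x'_\infty$ have the same $y$ and the same reduction in $U$. So they define the same point of $U(R_1)$.

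Let $K=\Frac O'$. We have
\begin{equation}\label{eq:patch}
\Frac R_0\cap\Frac R_\infty=K(z)\,.
\end{equation}
Indeed, by Weierstrass preparation, an element of the intersection can be multiplied by a nonzero polynomial so that it lies in $R_0\cap w^{-s}R_\infty$ for some $s$, and this set consists of polynomials. Our point is thus a morphism $\phi:\PP^1_K\to X$.

For $1\leq i\leq n$, the image of the linear part of $\Xi$ at $(\xi,\eta)$ contains $(0,t^Cfw\,\be_i)$. So there are vectors
$$v_i=fw\,(t^C\be_i+w\eta_i)\in W(x')\,,\qquad\text{with }\eta_i\in R_\infty^n\,.$$
They are linearly independent. They lie in $w\,W(x'_\infty)$, because $fR_\infty^n\subset W(x'_\infty)$. By \eqref{eq:patch}, they are rational sections of $\phi^*TX$. Every closed point of $\PP^1_K$ is a point of $\Spec R_0[1/t]$ or of $\Spec R_\infty[1/t]$, and $(x')$ and $(x'_\infty)$ contain powers of $t$. Hence the $v_i$ are regular sections, and they vanish at $w=0$. So $\phi^*TX\otimes\cO(-1)$ is generically generated by its global sections, and $\phi^*TX$ is ample.
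\end{proof}

This proves the main Theorem. Known results on separably rationally connected varieties now apply in all characteristics.

\begin{corollary}
\mbox{}
\begin{enumerate}
\item Let $C$ be a smooth curve over $k$, and let $\mathcal X\subset\PP^N\times C$ be a flat family of complete intersections whose general fiber is smooth and Fano. Then the sections of $\mathcal X\to C$ are Zariski dense, and they satisfy weak approximation at the places where the fiber is smooth.
\item A smooth Fano complete intersection over a local field has finitely many $R$-equivalence classes of rational points.
\item For each $N$ there is an integer $e_N$ such that every smooth Fano complete intersection in $\PP^N$, over any algebraically closed field, contains a very free curve of degree at most $e_N$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) a section exists by Tsen's theorem, and we apply \cite[IV.6.10]{Ko1} and \cite[Theorem 1.4, Remark 1.5]{STZ}. Statement (2) follows from \cite{Ko2}. For (3), these complete intersections are parametrized by a scheme of finite type over $\mathbb Z$. Containing a very free curve of given degree is an open condition on it. By the main Theorem and \cite{KMM} these open subsets form a cover, so finitely many of them suffice.
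\end{proof}

\section{An example in small characteristic}

The following well-known example shows that the bubbles cannot be replaced by free lines or conics. Let $X\subset\PP^N$ be the hypersurface $\sum x_i^{q+1}=0$, with $N\geq q+1$. The partial derivatives of the equation are the $x_i^q$. So there is an exact sequence
$$0\longrightarrow\cO_X\longrightarrow\Fr_q^*\big(\Omega_{\PP^N}(1)|_X\big)\otimes\cO_X(1)\longrightarrow TX\longrightarrow0\,.$$
On a rational curve of degree $e>0$, the bundle $\Omega_{\PP^N}(1)$ has a summand of negative degree. The middle term then has a summand of degree at most $e-q$. Hence no curve of degree less than $q$ is free, although $X$ is Fano and has very free curves by the main Theorem. For $N=q+1$, a superlinear lower bound for the degree of a free curve is proved in \cite{Ch}.

\vskip 5mm

Our method leaves two questions open.
\begin{itemize}
\item It gives no explicit value of $e_N$, since Proposition \ref{prop:bubble} and Lemma \ref{lemm:balance} are proved by contradiction.
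\item We do not know whether every smooth Fano variety of Picard number one with Frobenius semistable tangent bundle is separably rationally connected. Our construction of the bubble in Proposition \ref{prop:bubble} relies on counting the equations of the affine cone over $X$.
\end{itemize}

\begin{thebibliography}{KMM}

\bibitem[Ba]{Ba} M. Ba\v{c}\'ak, \emph{Convex analysis and optimization in Hadamard spaces}, De Gruyter, 2014.

\bibitem[BMR]{BMR} R. Beheshti, S. Mukhopadhyay and E. Riedl, Separable rational connectedness and $k$-plane sections of hypersurfaces, arXiv:2512.15903.

\bibitem[BCM]{BCM} I. Biswas, P.-E. Chaput and Ch. Mourougane, Stability of the tangent bundle of $G/P$ in positive characteristics, arXiv:1507.03026.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Ca]{Ca} F. Campana, Connexit\'e rationnelle des vari\'et\'es de Fano, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{25} (1992), 539--545.

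\bibitem[CZ]{CZ} Q. Chen and Y. Zhu, Very free curves on Fano complete intersections, \emph{Algebr. Geom.} \textbf{1} (2014), 558--572.

\bibitem[Ch]{Ch} R. Cheng, Free curves in Fano hypersurfaces must have high degree, arXiv:2404.17341.

\bibitem[Dr]{Dr} V. Drinfeld, On the Grinberg--Kazhdan formal arc theorem, arXiv:math/0203263.

\bibitem[FW]{FW} G. Faltings and G. W\"ustholz, Diophantine approximations on projective spaces, \emph{Invent. Math.} \textbf{116} (1994), 109--138.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HH]{HH} D. Harbater and J. Hartmann, Patching over fields, \emph{Israel J. Math.} \textbf{176} (2010), 61--107.

\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann and E. Riedl, Globally $F$-regular varieties are rationally chain connected, arXiv:2611.25068.

\bibitem[Ko1]{Ko1} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

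\bibitem[Ko2]{Ko2} J. Koll\'ar, Rationally connected varieties over local fields, \emph{Ann. of Math.} \textbf{150} (1999), 357--367.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, Rational connectedness and boundedness of Fano manifolds, \emph{J. Differential Geom.} \textbf{36} (1992), 765--779.

\bibitem[La]{La} A. Langer, Semistable sheaves in positive characteristic, \emph{Ann. of Math.} \textbf{159} (2004), 251--276.

\bibitem[Lt]{Lt} S. G. Langton, Valuative criteria for families of vector bundles on algebraic varieties, \emph{Ann. of Math.} \textbf{101} (1975), 88--110.

\bibitem[LT]{LT} B. Lehmann and S. Tanimoto, Geometric Manin's conjecture in characteristic $p$, arXiv:2601.09227.

\bibitem[MR1]{MR1} V. B. Mehta and A. Ramanathan, Semistable sheaves on projective varieties and their restriction to curves, \emph{Math. Ann.} \textbf{258} (1982), 213--224.

\bibitem[MR2]{MR2} V. B. Mehta and A. Ramanathan, Homogeneous bundles in characteristic $p$, in \emph{Algebraic geometry---open problems}, Lecture Notes in Math. 997, Springer, 1983, 315--320.

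\bibitem[RR]{RR} S. Ramanan and A. Ramanathan, Some remarks on the instability flag, \emph{T\^ohoku Math. J.} \textbf{36} (1984), 269--291.

\bibitem[STZ]{STZ} J. M. Starr, Z. Tian and R. Zong, Weak approximation for Fano complete intersections in positive characteristic, arXiv:1811.02466.

\bibitem[Ti]{Ti} Z. Tian, Separable rational connectedness and stability, arXiv:1312.4238.

\bibitem[WW]{WW} J. Waldron and J. Witaszek, An irregular smooth Fano fourfold in positive characteristic, arXiv:2609.29924.

\bibitem[Zh]{Zh} Y. Zhu, Fano hypersurfaces in positive characteristic, arXiv:1111.2964.

\end{thebibliography}

\end{document}
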